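\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{asst}{Assumption}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\mom}[1]{|\!|\!|#1|\!|\!|}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\PP{\mathbb P}
\def\cF{\mathcal F}
\def\e{\mathrm e}
\def\im{\mathrm i}
\def\di{\mathrm d}
\def\wt{\widetilde}
\def\wh{\widehat}
\def\Re{\operatorname{Re}}

\title{Scattering of nonlinear wave packets in a fluctuating potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the mass-subcritical nonlinear Schr\"odinger equation on $\R^d$ with a real Gaussian potential that is white in time and homogeneous in space. If the power exceeds $1+\frac4{3d}$, we prove that every solution of finite mass almost surely scatters to a solution of the linear random equation. The sign of the nonlinearity, the size of the data and the (non-zero) strength of the noise are arbitrary. The result includes the focusing cubic equation on the line, and the threshold is sharp for $d\ge2$.
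\end{abstract}
\maketitle

\section{Introduction}

A soliton in a fluctuating medium sheds radiation, and perturbation theory suggests that it cannot last forever; see the review \cite{BKKS}. One is led to expect that persistent, spatially homogeneous noise eventually disperses any wave packet that does not collapse, after which the nonlinearity should cease to matter. The difficulty in proving this is that a real potential conserves mass. There is no damping, and a large solution never becomes small in $L^2$.

We consider the equation
\begin{equation}\label{NLS}
\im\,\di u=\Big(-\tfrac12\Delta u+\mu|u|^{p-1}u\Big)\di t+u\circ\di W,\qquad u(0)=u_0\in L^2(\R^d),
\end{equation}
where
\begin{enumerate}
\item $\mu\in\R$ and $1<p<1+4/d$,
\item $W$ is a real centered Gaussian field with $\E\,W(t,x)W(s,y)=\min(t,s)R(x-y)$, and
\item the product is taken in the Stratonovich sense, so that $\norm{u(t)}_2$ is constant.
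\end{enumerate}
The $L^2$ Cauchy theory for such equations is due to de Bouard and Debussche \cite{dBD}; see also \cite{Ho}. Herr, R\"ockner and Zhang \cite{HRZ} proved scattering when the noise dies out in time, and with high probability when it is strong and does not conserve mass. Fan and Xu \cite{FX} and Fan, Xu and Zhao \cite{FXZ} obtained decay and scattering for noise that is small and localized in space, in dimension at least three. For homogeneous noise, Fannjiang \cite{Fa} derived bounds of order $t^3$ on the mean square displacement from the virial identity. Such bounds do not prevent most of the mass from staying in a soliton. We know of no scattering theorem for \eqref{NLS} with homogeneous noise of decaying spatial correlation, even for small data.

Much more is known when $\mu=0$. On the lattice, Kang and Schenker \cite{KS} and Hamza, Kang and Schenker \cite{HKS} proved diffusion in Markov potentials, starting from a formula of Pillet \cite{Pi}. In the continuum the mean square displacement grows like $t^3$ \cite{JK,FLM,HKOS}. Higher moments of the linear wave obey closed equations \cite{DP}. These have been used to prove self-averaging and Gaussian statistics in various scaling limits \cite{PRS,GS,BN}. For the nonlinear problem we need instead estimates for a fixed noise that hold for all times and are uniform over the unit ball of $L^2$.

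Let $U(t)$ be the random propagator of the linear equation. Our main result, in short, is that for $p>1+\frac4{3d}$ there is almost surely a state $u_+$ with
\begin{equation}\label{scatter}
\lim_{t\to\infty}\norm{u(t)-U(t)u_+}_2=0 .
\end{equation}
In addition, all of the mass spreads on the scale $t^{3/2}$ with a deterministic Gaussian profile.

The exponent has a simple meaning. A wave spread over a distance $t^{3/2}$ has amplitude $t^{-3d/4}$, so the potential $|u|^{p-1}$ is integrable in time exactly when $p>1+\frac4{3d}$. Without noise the corresponding threshold is $1+\frac2d$ \cite{St,Ba}, and in the focusing case solitons of arbitrarily small mass obstruct scattering at every subcritical power. A good example to keep in mind is
\[
\im\,\di u=\big(-\tfrac12\partial_x^2u-|u|^2u\big)\di t+u\circ\di W,\qquad R(x)=\lambda^2\e^{-x^2},
\]
on the line. For $\lambda=0$ this equation is integrable, it has stable solitons, and its radiation carries a logarithmic phase correction. For every $\lambda\ne0$ and every $u_0\in L^2$, \eqref{scatter} holds with probability one.

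Our starting point is the mechanism of \cite{KS,HKS}. Translation invariance splits the mean density matrix into fibres labelled by a wave vector $k$. The fluctuations of the potential difference between two points damp the off-diagonal part of each fibre, and the fibres near $k=0$ determine the spreading. We apply this decomposition also to the \emph{mean square} of the density matrix. There the damping becomes the jump rate of a classical Markov process, and we deduce that no linear wave can stay concentrated (Section \ref{sec:fibre}). In Section \ref{sec:decay} this weak statement is improved to a sharp dispersive estimate. In Section \ref{sec:nonlinear} we hide the nonlinearity in the noise for a long but finite time, at a cost that depends only on the mass. This gives scattering with probability bounded below, and a zero-one law completes the proof.

\section{Statement of the main result: Almost sure scattering}

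\subsection{Assumptions}

\begin{asst}
The covariance is $R(x)=\int\e^{\im\xi\cdot x}S(\xi)\,\di\xi$, where $S$ is an even Schwartz function and $S>0$ almost everywhere.
\end{asst}

This allows Gaussian covariances and all non-zero smooth covariances of compact support. We put
\[
R_0=R(0),\qquad D(y)=R_0-R(y)\ge0,\qquad \Theta=\int\xi\otimes\xi\,S(\xi)\,\di\xi .
\]
The matrix $\Theta$ is positive definite. Write $R=\rho*\rho$ with $\wh\rho$ a multiple of $\sqrt S$. We realize the noise as $W=\sum_je_j\beta_j$. Here the $e_j$ are the convolutions of $\rho$ with the elements of a real orthonormal basis of $L^2$, and the $\beta_j$ are independent Brownian motions for a filtration $(\cF_t)$. Since $\sum_je_j(x)e_j(y)=R(x-y)$, every bounded operator $O$ satisfies
\begin{equation}\label{sumrule}
\sum_j\ip{e_j\phi,Oe_j\phi'}=\int S(\xi)\ip{\e^{\im\xi\cdot x}\phi,O\e^{\im\xi\cdot x}\phi'}\,\di\xi .
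\end{equation}

\begin{asst}
The nonlinearity $N(u)=|u|^{p-1}u$ is mass-subcritical: $1<p<1+4/d$.
\end{asst}

We write $\norm\cdot_r$ for the norm of $L^r(\R^d)$, $\mom\cdot_m$ for that of $L^m(\PP)$, and $U_0(t)=\e^{\im t\Delta/2}$. A pair $(q,r)$ is \emph{admissible} if $\frac2q=d(\frac12-\frac1r)$, $2\le r<\infty$ and $q>2$. Consider the It\^o equation
\begin{equation}\label{forced}
\di z=\big(\tfrac\im2\Delta-\tfrac12R_0\big)z\,\di t-\im z\,\di W+F\,\di t .
\end{equation}
A solution of \eqref{NLS} is an adapted mild solution of \eqref{forced} with $F=-\im\mu N(z)$, whose paths are continuous in $L^2$ and locally in $L^q_tL^r_x$ for admissible pairs. It exists globally, is unique, and conserves mass. The standard argument is recalled in Section \ref{sec:exist}.

For $F=0$, It\^o's formula shows that inner products of solutions are conserved. Solving on a countable dense set of data, we obtain for each integer $n\ge0$ random isometries $U(t,n)$, $t\ge n$, independent of $\cF_n$. Let $U(t)=U(t,0)$. The operators $U(n)$ are almost surely unitary. Indeed, the Wiener chaos expansion and \eqref{sumrule} give
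\[
\E\norm{U(t)^*\phi}_2^2=\e^{-R_0t}\sum_{l\ge0}\frac{(R_0t)^l}{l!}\norm\phi_2^2=\norm\phi_2^2 .
\]
We say that $u$ \emph{scatters} if \eqref{scatter} holds for some $u_+\in L^2$. This is equivalent to
\begin{equation}\label{cauchy}
\lim_{n\to\infty}\ \sup_{t\ge n}\norm{u(t)-U(t,n)u(n)}_2=0 .
\end{equation}

\subsection{Main result}
Let $\mathcal G$ be the centered Gaussian probability measure on $\R^d$ with covariance $\Theta/3$.

\begin{thm}\label{thm:main}
Let $d\ge1$, $\mu\in\R$ and $u_0\in L^2(\R^d)$.
\begin{enumerate}
\item[(i)] If $p>1+\frac4{3d}$, then almost surely $u$ scatters and
\begin{equation}\label{profile}
t^{3d/2}|u(t,t^{3/2}y)|^2\,\di y\ \longrightarrow\ \norm{u_0}_2^2\,\mathcal G(\di y)
\end{equation}
weakly as $t\to\infty$.
\item[(ii)] If $p\le1+\frac4{3d}$, $p<2$, $\mu\neq0$ and $u_0\ne0$, then almost surely $u$ does not scatter.
\end{enumerate}
\end{thm}

The proof rests on the following estimate for the linear equation.

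\begin{thm}\label{thm:linear}
For $2\le r<\infty$ and $1\le m<\infty$ there is $C<\infty$ such that, for all $v_0\in L^2$ and $t\ge0$,
\[
\mom{\,\norm{U(t)v_0}_r}_m\le C\e^{-R_0t/2}\norm{U_0(t)v_0}_r+C(1+t)^{-\frac{3d}2(\frac12-\frac1r)}\norm{v_0}_2 .
\]
\end{thm}

By Minkowski's inequality and the Strichartz estimate for $U_0$, it follows that for admissible $(q,r)$
\begin{equation}\label{decay}
\mom{\,\norm{U(\cdot)v_0}_{L^q([n,n+1];L^r)}}_m\le C(1+n)^{-3/q}\norm{v_0}_2 .
\end{equation}

\begin{rem*}
The data in \eqref{decay} are not assumed to be localized. No such decay holds for the free evolution, since a free wave can be prepared so as to focus at any given time.

The condition $p<2$ in Theorem \ref{thm:main}(ii) is automatic for $d\ge2$, so there the theorem decides every subcritical power. For $d=1$ we leave open the range $2\le p\le7/3$. We do not treat the critical power, and the proof gives no useful estimate for the lifetime of a soliton.
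\end{rem*}

\section{Fibre analysis of the density matrix}\label{sec:fibre}

Let $v_t=U(t)v_0$ with $\norm{v_0}_2=1$. The fibre of the density matrix at wave vector $k$ is
\[
A_t(k,y)=\int\e^{\im k\cdot x}\,\overline{v_t(x-y/2)}\,v_t(x+y/2)\,\di x .
\]
We have $|A_t|\le1$ and, by Plancherel's theorem,
\begin{equation}\label{marginal}
(2\pi)^{-d}\int|A_t(k,y)|^2\,\di k=\int|v_t(x)|^2|v_t(x+y)|^2\,\di x .
\end{equation}
The noise enters $A_t$ through $W(x+y/2)-W(x-y/2)$. It\^o's formula and \eqref{sumrule} give
\begin{equation}\label{fibre}
\begin{gathered}
\di A_t=\big(k\cdot\nabla_y-D(y)\big)A_t\,\di t+\di\mathcal M_t,\\
\di\ip{\mathcal M,\overline{\mathcal M}}_t=\int4\sin^2(\xi\cdot y/2)\,|A_t(k+\xi,y)|^2S(\xi)\,\di\xi\,\di t .
\end{gathered}
\end{equation}
These equations are read along the lines $y+tk=\text{const}$, so no regularity is needed. Since $2D(y)=\int4\sin^2(\xi\cdot y/2)S(\xi)\di\xi$, the function $\Phi_t=(2\pi)^{-d}\E|A_t|^2$ is a mild solution of
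\begin{equation}\label{kinetic}
\partial_t\Phi=k\cdot\nabla_y\Phi+\int4\sin^2(\xi\cdot y/2)\big[\Phi(k+\xi,y)-\Phi(k,y)\big]S(\xi)\,\di\xi .
\end{equation}

This is a form of the classical fourth moment equation; compare \cite{GS}. It is also the forward equation of a Markov process $(k_t,y_t)$, in which $\dot y=-k$ and $k$ jumps by $\xi$ at the rate $4\sin^2(\xi\cdot y/2)S(\xi)\di\xi$. The total rate is bounded, so mild solutions in $L^1$ are unique. Hence $\Phi_t$ is the density of this process started from $\Phi_0$. Note that $\Phi_t\le(2\pi)^{-d}$.

We measure concentration by
\[
J(\phi)=\iint|\Delta R(x-x')|\,|\phi(x)|^2|\phi(x')|^2\,\di x\,\di x'\le C\norm\phi_2^4 .
\]
The Cauchy--Schwarz and triangle inequalities give
\begin{gather}
\int|\xi|^2S(\xi)\,|\ip{\phi,\e^{\im\xi\cdot x}\phi'}|^2\,\di\xi\le J(\phi)^{1/2}J(\phi')^{1/2},\label{J1}\\
|J(\phi)^{1/2}-J(\phi')^{1/2}|\le C\norm{\phi-\phi'}_2\big(\norm\phi_2+\norm{\phi'}_2\big).\label{J2}
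\end{gather}

\begin{lem}\label{lem:pair}
For all $v_0\in L^2$ and $T\ge1$,
\[
\int_0^T\E J(U(t)v_0)\,\di t\le CT^{11/12}\norm{v_0}_2^4 .
\]
\end{lem}

\begin{proof}
Let $\norm{v_0}_2=1$. By \eqref{marginal},
\[
\E J(v_t)=\E|\Delta R(y_t)|\le C\sum_{L\ge1}L^{-3}\,\PP(|y_t|\le L).
\]
It is therefore enough to show that the expected time spent in $\{|y|\le L\}$ before time $T$ is at most $CLT^{11/12}$. Put $K=T^{1/12}$ and distinguish three regions.

First let $|k|>K$. A flight between two jumps then spends time at most $2L/K$ in $\{|y|\le L\}$, and the expected number of flights is at most $CT$. This region contributes at most $CLT/K$.

The region $|k|\le K$, $|y|<K^{-2}$ contributes at most $CTK^{-d}$, because $\Phi_t$ is bounded.

For the region $|k|\le K$, $|y|\ge K^{-2}$ we use $\varphi(k)=(K^2+|k|^2)^{1/2}$. This function is convex and $1$-Lipschitz, and its Hessian is at least $c/K$ for $|k|\le2K$. Moreover,
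\[
\int_{|\xi|\le1}|\xi|^2\sin^2(\xi\cdot y/2)S(\xi)\,\di\xi\ge c\min(|y|^2,1),
\]
by Taylor's formula for small $y$, the Riemann--Lebesgue lemma for large $y$, and continuity in between. The jumps are symmetric, so the generator applied to $\varphi$ is non-negative everywhere and is at least $cK^{-5}$ in our region. Also, $k_t-k_0$ is a martingale with variance at most $Ct$. By Dynkin's formula, the expected time in the region is at most
\[
CK^5\,\E[\varphi(k_T)-\varphi(k_0)]\le CK^5\,\E|k_T-k_0|\le CK^5T^{1/2}.
\]
Each of the three contributions is at most $CLT^{11/12}$.
\end{proof}

The fibres near $k=0$ now give the profile of a linear wave.

\begin{lem}\label{lem:profile}
For $\mu=0$ and each $u_0\in L^2$, \eqref{profile} holds almost surely.
\end{lem}

\begin{proof}
Since $U(t)$ is isometric, we may assume that $v_0=u_0$ is a unit vector lying in $H^1$. Fix $k$ and let $k'=t^{-3/2}k$. By \eqref{fibre},
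\[
\E A_t(k',0)=\exp\Big(-\int_0^tD(sk')\,\di s\Big)A_0(k',tk')\longrightarrow\e^{-k\cdot\Theta k/6}.
\]
The functional $J$ is unchanged by translations and phase factors. Thus \eqref{fibre}, \eqref{J1} and Lemma \ref{lem:pair} bound the variance of $A_t(k',0)$ by
\[
t^2|k'|^2\int_0^t\E J(v_\tau)\,\di\tau\le C|k|^2t^{-1/12}.
\]
This gives almost sure convergence along $t_j=j^{24}$.

The continuity equation gives $|\partial_tA_t(k,0)|\le|k|\norm{\nabla v_t}_2$, and It\^o's formula gives $\E\norm{\nabla v_t}_2^2=\norm{\nabla v_0}_2^2+t\operatorname{tr}\Theta$. So the oscillation of $t\mapsto A_t(t_j^{-3/2}k,0)$ on $[t_j,t_{j+1}]$ has second moment $O(j^{-2})$, and it tends to zero almost surely. By Fubini's theorem, almost surely the characteristic functions converge for almost every $k$. This implies weak convergence with the scale $t_j^{3/2}$ for $t\in[t_j,t_{j+1}]$. Since $t_{j+1}/t_j\to1$, the lemma follows.
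\end{proof}

\section{Decay of linear waves and the proof of Theorem \ref{thm:linear}}\label{sec:decay}

Fix the final time $t$. For $0\le\tau\le t$ write $s=t-\tau$ and $w_\tau=U_0(s)v_\tau$. Then $w_0=U_0(t)v_0$, $w_t=v_t$, and
\begin{equation}\label{weq}
\di w=-\im\sum_jE_jw\,\di\beta_j-\tfrac12R_0w\,\di\tau,\qquad E_j=U_0(s)e_jU_0(-s).
\end{equation}
By \eqref{sumrule}, quadratic sums over the $E_j$ may be replaced by integrals, against $S(\xi)\di\xi$, over the unitaries $V_\xi=U_0(s)\e^{\im\xi\cdot x}U_0(-s)$. By Galilean invariance, $V_\xi$ is translation by $s\xi$ followed by multiplication by a phase. Thus $fV_\xi=V_\xi f(\cdot+s\xi)$ for any multiplication operator $f$.

For a smooth bounded real weight $f_s$, the process $\ip{w_\tau,f_sw_\tau}$ therefore has drift and quadratic variation rate
\begin{equation}\label{ito}
\ip{w,(\mathcal L_s-\partial_s)f_s\,w}\qquad\text{and}\qquad
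\int\big|\ip{w,V_\xi\big(f_s(\cdot+s\xi)-f_s\big)w}\big|^2S(\xi)\,\di\xi ,
\end{equation}
where $\mathcal L_sf(x)=\int[f(x+s\xi)-f(x)]S(\xi)\di\xi$.

\subsection{Moments of the local mass}
Let $\ip y=(1+|y|^2)^{1/2}$ and
\[
\Psi(y)=\ip y^{-d-2},\qquad\Psi_s(x)=s^{-3d/2}\Psi(s^{-3/2}x).
\]

\begin{lem}\label{lem:mass}
For each $n\ge2$ there are $s_*\ge1$ and $C<\infty$ such that, for all $v_0$, all $x$ and $s_*\le s\le t$,
\[
\mom{(\Psi_s*|w_{t-s}|^2)(x)}_n\le Cs\,(\Psi_t*|w_0|^2)(x).
\]
\end{lem}

For a weight of width $s^{3/2}$, the relative quadratic variation in \eqref{ito} is at most $C\di s/s$. This just fails to be integrable. We gain a small power of $s$ by applying Lemma \ref{lem:pair} to the part of the wave that is seen by the weight.

\begin{proof}
By translation invariance we take $x=0$. Put $\delta=1/(200n)$.

\emph{Step 1: a supersolution.} Let
\[
\mathcal K=-\tfrac{3d}2-\tfrac32y\cdot\nabla-\tfrac12\nabla\cdot\Theta\nabla,\qquad g(y)=\exp\big(-\tfrac32y\cdot\Theta^{-1}y\big).
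\]
Then $\mathcal Kg=0$ and $\mathcal K\Psi=(3+O(\ip y^{-2}))\Psi$, so $\mathcal K\Psi\ge2\Psi-C_1g$ for some $C_1>0$. With $y=s^{-3/2}x$, define
\[
f_s(x)=s^{-3d/2}\Big[\big(1-C_1\delta^{-1}s^{-\delta}\big)g(y)+s^{-\delta}\Psi(y)\Big].
\]
Direct differentiation gives
\[
\partial_sf_s-\tfrac12s^2\nabla\cdot\Theta\nabla f_s=s^{-1-\delta-3d/2}\big[C_1g+(\mathcal K-\delta)\Psi\big](y)\ge s^{-1-\delta}\Psi_s .
\]
Derivatives of $f_s$ of order $l$ are $O(s^{-3l/2}\Psi_s)$, and $\Psi(y+y')\le C\ip{y'}^{d+2}\Psi(y)$. By Taylor's formula, $\mathcal L_sf_s=\frac12s^2\nabla\cdot\Theta\nabla f_s+O(s^{-3/2}\Psi_s)$. Hence, for $s\ge s_*$ with $s_*$ large,
\begin{equation}\label{super}
\mathcal L_sf_s\le\partial_sf_s,\qquad s^{-\delta}\Psi_s\le f_s\le C\Psi_s .
\end{equation}
Set
\[
b=\Psi_s^{1/2},\qquad Q_\tau=\ip{w_\tau,f_sw_\tau},\qquad z_\tau=U_0(-s)bw_\tau,\qquad B_\tau=\norm{z_\tau}_2^2 .
\]
Then $Q$ has non-positive drift, and $s^{-\delta}B\le Q\le CB$.

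\emph{Step 2: the quadratic variation.} The weight $b$ satisfies
\begin{equation}\label{slow}
|b(x+s\xi)-b(x)|\le Cs^{-1/2}\ip\xi^Cb(x),\qquad|\partial_sb|\le Cs^{-1}b .
\end{equation}
Together with Taylor's formula this yields
\[
f_s(x+s\xi)-f_s(x)=b(x+s\xi)\Big[s^{-1/2}\xi\cdot c_s(x)+O\big(s^{-1}\ip\xi^Cb(x)\big)\Big],
\]
where $c_s=s^{3/2}\nabla f_s/b$ obeys $|c_s|\le Cb$. Inserted in the inner product in \eqref{ito}, the first term gives $s^{-1/2}\xi\cdot\ip{z,\e^{\im\xi\cdot x}U_0(-s)c_sw}$, and the second gives $O(s^{-1}\ip\xi^CB)$. By \eqref{J1},
\begin{equation}\label{bracket}
\frac{\di\ip Q}{\di\tau}\le Cs^{-1}B\,J(z)^{1/2}+Cs^{-2}B^2 .
\end{equation}

\emph{Step 3: one block of time.} Start at a time $\tau_0$, with $s_0=t-\tau_0\ge s_*$. Consider the block of length $T=s_0^{1/4}$, cut short if $s$ reaches $s_*$. On the block $s$ is comparable to $s_0$. Let $\E_0$ denote expectation given $\cF_{\tau_0}$, and write $B_*=B_{\tau_0}$.

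Apply \eqref{ito} with the weight $\Psi_s$. By \eqref{slow}, the drift of $B$ is at most $Cs^{-1/2}B$ and its quadratic variation rate is at most $Cs^{-1}B^2$. Gronwall's inequality gives
\begin{equation}\label{Bmom}
\E_0B_\tau^l\le C_lB_*^l\qquad(l\ge1)
\end{equation}
throughout the block.

Let $z^0$ be the solution of the linear equation that equals $z$ at time $\tau_0$. By \eqref{weq}, the difference $a=U_0(s)(z-z^0)$ satisfies
\[
\di a=-\im\sum_j\big(E_ja+[b,E_j]w\big)\di\beta_j-\tfrac12R_0a\,\di\tau-(\partial_sb)w\,\di\tau .
\]
We have $\sum_j\norm{E_ja}_2^2=R_0\norm a_2^2$, and \eqref{slow} gives $\sum_j\norm{[b,E_j]w}_2^2\le Cs^{-1}B$. The terms $\pm R_0\norm a_2^2$ cancel in the drift of $\norm a_2^2$, which is therefore at most
\[
Cs^{-1/2}B^{1/2}\norm a_2+Cs^{-1}B\le Cs^{-1/2}(B+B_*).
\]
Here we used $\norm a_2\le B^{1/2}+B_*^{1/2}$. It follows that $\E_0\norm{z-z^0}_2^2\le Cs_0^{-1/4}B_*$. With \eqref{J2}, \eqref{Bmom} and the Cauchy--Schwarz inequality we obtain
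\[
\E_0\big[B^{n-1}J(z)^{1/2}\big]\le CB_*^{n-1}\big(\E_0J(z^0)\big)^{1/2}+Cs_0^{-1/8}B_*^n .
\]
By Lemma \ref{lem:pair}, the integral of $(\E_0J(z^0))^{1/2}$ over the block is at most $CT^{23/24}B_*=CTs_0^{-1/96}B_*$. Now apply It\^o's formula to $Q^n$ and use \eqref{bracket}. For every $\tau$ in the block,
\[
\E_0Q_\tau^n\le Q_{\tau_0}^n+CTs_0^{-1-1/96}B_*^n\le\big(1+CTs_0^{-1-1/200}\big)Q_{\tau_0}^n ,
\]
since $B_*^n\le s_0^{1/200}Q_{\tau_0}^n$.

\emph{Step 4: iteration.} Cover $[0,t-s]$ by consecutive blocks. The sum of $Ts_0^{-1-1/200}$ over the blocks is at most $C\int_1^\infty s^{-1-1/200}\di s$. Hence $\E Q_{t-s}^n\le CQ_0^n$, and the lemma follows from \eqref{super}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:linear}}
We may assume that $m\ge\max(r,4)$ and $w_0\in L^r$. Let $S_s(x)=s^{-d}S(x/s)$, so that $\sum_j|E_jw|^2=S_s*|w|^2$. Integrate \eqref{weq} at a fixed point $x$. The Burkholder--Davis--Gundy and Minkowski inequalities give, for almost every $x$,
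\begin{multline}\label{pointwise}
\mom{w_\tau(x)}_m^2\le2\e^{-R_0\tau}|w_0(x)|^2\\
+C\int_0^\tau\e^{-R_0(\tau-\tau')}\mom{(S_{t-\tau'}*|w_{\tau'}|^2)(x)}_{m/2}\,\di\tau' .
\end{multline}
Let $Z_\tau$ be the $L^r$ norm of $x\mapsto\mom{w_\tau(x)}_m$. By Minkowski's and Young's inequalities, the last moment in \eqref{pointwise} has $L^{r/2}_x$ norm at most $R_0Z_{\tau'}^2$. Applied to the Picard iterates of \eqref{weq}, this bound shows that $Z_\tau\le C\e^{C\tau}\norm{w_0}_r$. In particular $Z$ is finite.

Take $s_*$ from Lemma \ref{lem:mass} with $n=m/2$, and suppose $t\ge s_*$. For $s\ge1$ we have $S_s\le Cs^{d/2}\Psi_s$. So for $t-s_*\le\tau\le t$, the part of the integral in \eqref{pointwise} with $t-\tau'\ge s_*$ is at most
\[
C\int_{s_*}^\infty\e^{-R_0s}s^{1+d/2}\,\di s\ (\Psi_t*|w_0|^2)(x).
\]
Taking norms in $L^{r/2}_x$, we find
\[
Z_\tau^2\le C\e^{-R_0t}\norm{w_0}_r^2+C\norm{\Psi_t}_{r/2}\norm{v_0}_2^2+C\int_{t-s_*}^\tau Z_{\tau'}^2\,\di\tau' .
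\]
We have $\norm{\Psi_t}_{r/2}=Ct^{-3d(1/2-1/r)}$, and $\mom{\,\norm{v_t}_r}_m\le Z_t$ because $m\ge r$. Gronwall's inequality on this interval of fixed length proves the theorem for $t\ge s_*$. For $t<s_*$ the bound $Z_t\le C\e^{Ct}\norm{w_0}_r$ suffices.\qed

\section{The nonlinear equation and the proof of Theorem \ref{thm:main}}\label{sec:nonlinear}

Except in Section \ref{sec:no}, we allow $u_0$ to be $\cF_0$-measurable, with $\norm{u_0}_2^2\le M$ for a constant $M$. Constants may depend on $M$, $\mu$, $p$ and $R$, but not otherwise on $u_0$.

\subsection{Local estimates}\label{sec:exist}
Let $I$ be an interval of length at most $T$, with left endpoint $t_0$. Let $Y(I)$ be a finite sum of spaces $L^{\tilde q'}(I;L^{\tilde r'})$ with $(\tilde q,\tilde r)$ admissible. For adapted $F$, admissible $(q,r)$ and $2\le m<\infty$, the solution of \eqref{forced} satisfies
\begin{equation}\label{strich}
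\mom{\,\norm z_{L^\infty(I;L^2)\cap L^q(I;L^r)}}_m\le C_T\mom{\,\norm{z(t_0)}_2+\norm F_{Y(I)}}_m .
\end{equation}
This is the stochastic Strichartz estimate of \cite{BM,Ho}. It uses only that $\sum_j\norm{e_jz}_2^2=R_0\norm z_2^2$. Indeed, the deterministic Strichartz estimates control the data and the forcing. Together with Burkholder's inequality in $L^2$ and in $L^q(I;L^r)$, they bound the stochastic convolution by $C|I|^{1/2}\mom{\sup_I\norm z_2}_m$. On short intervals this term and the damping term are absorbed, and one iterates.

Take an admissible pair $(q,r)$ with $p+1\le r\le2p$, and let $X(I)=L^q(I;L^r)$. The relation $\tilde r'=r/p$ defines an admissible pair with $2\le\tilde r\le p+1$. By H\"older's inequality,
\begin{equation}\label{holder}
\norm{N(u)}_{L^{\tilde q'}(I;L^{\tilde r'})}\le|I|^\theta\norm u_{X(I)}^p,\qquad\theta=1-\tfrac d4(p-1)>0 .
\end{equation}

Existence and uniqueness now follow as in \cite{dBD,Ho}. Multiply $N$ by a Lipschitz cutoff in $\norm u_{X([0,t])}/\Lambda$. The truncated nonlinearity has Lipschitz constant $C|I|^\theta\Lambda^{p-1}$ between the spaces in \eqref{holder}, so \eqref{strich} gives a unique fixed point on a short interval. It\^o's formula, applied to frequency truncations, shows that mass is conserved. If $\Lambda$ is large and $t_1$ is small in terms of $M$, the cutoff is inactive on $[0,t_1]$ with probability at least $1/2$. We restart at $t_1$, or at the activation time if that is earlier. By the conditional Borel--Cantelli lemma infinitely many steps have length $t_1$, so the solution is global.

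\subsection{Hiding the nonlinearity in the noise}
The potential $|u|^{p-1}$ need not belong to the Cameron--Martin space $\mathcal H$ of the noise, whose squared norm is a multiple of $\int|\wh h|^2/S$. We show that an element of $\mathcal H$ reproduces its effect as accurately as we wish, uniformly in the data. Let
\[
r_0=2+4/d,\qquad Y_0(I)=L^1(I;L^2)+L^{r_0'}(I\times\R^d).
\]

\begin{lem}\label{lem:cancel}
Given $T,\Lambda,\eta>0$ and $m\ge2$, there is a bounded continuous map $h$ from $\{\phi\in L^2:\norm\phi_2^2\le M\}$ to the real functions in $\mathcal H$ with the following property. Suppose that $\norm{u(t)}_2^2\le M$ and that $u$ solves \eqref{forced} on $[0,T]$ with
\[
F=-\im\mu\big(|u|^{p-1}-h(u)\big)u .
\]
If $\vartheta\le T$ is a stopping time with $\norm u_{L^{r_0}([0,\vartheta]\times\R^d)}\le\Lambda$, then $\mom{\,\norm F_{Y_0([0,\vartheta])}}_m\le\eta$.
\end{lem}

\begin{proof}
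We first show that the density of a free wave has some uniform regularity. Tao's bilinear restriction theorem \cite{Tao} states the following. If $\sigma>\frac{d+3}{d+1}$, and the supports of $\wh\phi$ and $\wh{\phi'}$ have diameter $O(\lambda)$ and distance comparable to $\lambda$, then
\[
\norm{(U_0\phi)(U_0\phi')}_{L^\sigma(\R^{1+d})}\le C\lambda^{-\nu}\norm\phi_2\norm{\phi'}_2,\qquad\nu=\tfrac{d+2}\sigma-d .
\]
Fix $\sigma$ slightly below $\frac{d+2}d$, so that $0<\nu<1$. Let $v=U_0(\cdot)\phi$, and split $\wh\phi$ into cubes whose side is a small multiple of $\lambda$. The Littlewood--Paley piece of $|v|^2$ at frequency $\lambda$ involves only pairs of cubes at distance comparable to $\lambda$. Each cube has boundedly many such partners, so this piece has $L^\sigma$ norm at most $C\lambda^{-\nu}\norm\phi_2^2$. Summing $\min(1,\lambda|y|)\lambda^{-\nu}$ over dyadic $\lambda$ gives
\begin{equation}\label{equi}
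\big\Vert\,|v(t,x+y)|^2-|v(t,x)|^2\big\Vert_{L^\sigma(\R^{1+d})}\le C|y|^\nu\norm\phi_2^2 .
\end{equation}

The map $h$ depends on parameters $L$, $K$ and $\epsilon$, chosen in this order. Let $\zeta(z)$ be $|z|^{p-1}$ times a smooth cutoff in $|z|$ that takes values in $[0,1]$, equals $1$ on $[1/L,L]$, and has compact support in $(0,\infty)$. Then $\zeta$ is bounded, it is Lipschitz both in $z$ and in $|z|^2$, and $\zeta(z)\le C_L|z|^2$. Let $\chi$ be a real function with $\wh\chi\in C_c^\infty$ and $\int\chi=1$, and put $\chi_K=K^d\chi(K\,\cdot)$. Define
\[
h_0(\phi)=\chi_K*\zeta(\phi),\qquad\wh{h(\phi)}=\mathbf 1_{\{S>\epsilon\}}\,\wh{h_0(\phi)} .
\]
Then $h$ is real-valued, and it is bounded and continuous as a map into $\mathcal H$. We estimate three errors.

First, considering separately $|u|<1/L$ and $|u|>L$, we have
\[
\norm{(|u|^{p-1}-\zeta(u))u}_{Y_0([0,\vartheta])}\le TL^{1-p}M^{1/2}+L^{p-1-4/d}\Lambda^{1+4/d}.
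\]
This is as small as we like for large $L$, which we now fix.

Second,
\[
\norm{h(u)-h_0(u)}_\infty\le C_LM\,\big|\{S\le\epsilon\}\cap\operatorname{supp}\wh{\chi_K}\big| .
\]
For any $K$ this tends to zero with $\epsilon$, by Assumption 1. So $(h-h_0)u$ can be made small in $L^1_tL^2_x$. We always take $\epsilon$ small enough that $\norm{h(u)}_\infty\le C_L$, with a constant independent of $K$.

Third, since $\frac12=\frac1{d+2}+\frac1{r_0}$, the $L^1_tL^2_x$ norm of $(\zeta(u)-h_0(u))u$ is at most $T^{1/2}\Lambda$ times
\[
\Xi=\norm{\zeta(u)-\chi_K*\zeta(u)}_{L^{d+2}([0,\vartheta]\times\R^d)} .
\]
The variable $\Xi$ is bounded by a constant independent of $K$ and $\epsilon$. It remains to make it small in probability.

Divide $[0,T]$ into intervals $[t_i,t_{i+1})$ of length $\ell$, and put $u^\ell(t)=U_0(t-t_i)u(t_i)$ on each. On the part of such an interval before $\vartheta$ we have, for every $L'>0$,
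\[
\norm F_{Y_0}\le C\ell\big(L'^{\,p-1}+C_L\big)M^{1/2}+CL'^{\,p-1-4/d}\Lambda^{1+4/d}.
\]
The infimum over $L'$ tends to zero with $\ell$. The noise and damping terms in Duhamel's formula are $O(\ell^{1/2})$ in $L^2(\PP;L^2)$. Therefore
\[
\E\int_0^\vartheta\norm{\zeta(u)-\zeta(u^\ell)}_{d+2}^{d+2}\,\di t\le C_L\,\E\int_0^\vartheta\norm{u-u^\ell}_2^2\,\di t\longrightarrow0
\]
as $\ell\to0$, uniformly in $K$, $\epsilon$ and $u$. Convolution with $\chi_K$ is bounded on $L^{d+2}$ uniformly in $K$. So we may fix a small $\ell$ and replace $u$ by $u^\ell$ in $\Xi$.

For each of the finitely many free waves $v$ that make up $u^\ell$, \eqref{equi} and $\sigma\le d+2$ give
\[
\iint|\zeta(v(t,x+y))-\zeta(v(t,x))|^{d+2}\,\di x\,\di t\le C_L|y|^{\nu\sigma}.
\]
By Minkowski's inequality, $\norm{\zeta(v)-\chi_K*\zeta(v)}_{L^{d+2}}\le C_LK^{-\nu\sigma/(d+2)}$. We choose $K$ large and finally $\epsilon$ small.
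\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(i)}
We remove $h(u)$ by a change of measure. The use of a Girsanov shift as a feedback control is borrowed from the ergodic theory of stochastic partial differential equations; see \cite{GMR} and the references there.

\emph{Exponents.} The exponent $q$ associated with $r=p+1$ is greater than $2$. The one associated with $r=2p$ is $\frac{4p}{d(p-1)}$, which is less than $3p$ precisely when $p>1+\frac4{3d}$. We can therefore choose the pair in \eqref{holder} with $2<q<3p$. Fix
\[
\frac1p<\kappa<\frac3q,\qquad\kappa_1=\min\Big(\frac3q,\kappa p\Big)>\kappa,
\]
and $m\ge2$ with $m(\kappa_1-\kappa)\ge2$. Write $X_n=X([n,n+1])$. Since $\kappa p>1$, splitting the sum at $j=n/2$ gives
\begin{equation}\label{conv}
\sum_{j=1}^n(n-j+1)^{-3/q}j^{-\kappa p}\le Cn^{-\kappa_1}.
\end{equation}

\emph{Change of measure.} An integer $T\ge1$ and numbers $\Lambda,\eta$ will be chosen below in terms of $M$. Let $h$ be given by Lemma \ref{lem:cancel}. By Girsanov's theorem,
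\[
\wt W(t)=W(t)+\mu\int_0^{t\wedge T}h(u(\tau))\,\di\tau
\]
is a Wiener process with covariance $R$ under an equivalent measure $\wt\PP$. Since $h$ is bounded in $\mathcal H$, we have $\E(\di\wt\PP/\di\PP)^2\le H$ for a constant $H$ independent of $u_0$. With the noise $\wt W$, the process $u$ solves \eqref{forced} with $F$ as in Lemma \ref{lem:cancel} before time $T$, and with $F=-\im\mu N(u)$ afterwards. The propagators $U(t,n)$ with $n\ge T$ are the same for the two noises. In the next step all moments refer to $\wt\PP$.

\emph{Scattering with positive probability.} Let $\vartheta$ be the first time $t$ at which one of the following holds:
\begin{align*}
&t\le T&&\text{and}\quad\norm u_{L^{r_0}([0,t]\times\R^d)}\ge\Lambda;\\
&t\in[n,n+1]\text{ for an integer }n\ge T&&\text{and}\quad\norm u_{X([n,t])}\ge n^{-\kappa}.
\end{align*}
Let $\wt u$ solve \eqref{forced} with noise $\wt W$, data $u_0$ and forcing $F\mathbf 1_{[0,\vartheta]}$. Then $\wt u=u$ up to time $\vartheta$. By linearity,
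\[
\wt u=v+z_{\rm in}+\sum_{j\ge T}z_j .
\]
Here $v$ is the unforced solution, while $z_{\rm in}$ and $z_j$ have zero data and carry the forcing on $[0,T]$ and on $[j,j+1]$ respectively.

By \eqref{strich}, \eqref{holder} and the definition of $\vartheta$,
\begin{equation}\label{zj}
\mom{\sup_t\norm{z_j(t)}_2+\norm{z_j}_{X_j}}_m\le Cj^{-\kappa p}.
\end{equation}
After time $j+1$ we have $z_j(t)=U(t,j+1)z_j(j+1)$. Applying \eqref{decay} conditionally on $\cF_{j+1}$, we get
\[
\mom{\,\norm{z_j}_{X_n}}_m\le C(n-j+1)^{-3/q}j^{-\kappa p}\qquad(n\ge j).
\]
In the same way, Lemma \ref{lem:cancel} gives $\mom{\,\norm{z_{\rm in}}_{X_n}}_m\le C_T\eta\,n^{-3/q}$ for $n\ge T$. Take $\eta=\min(1,1/C_T)$. Using \eqref{decay} for $v$, together with \eqref{conv} and \eqref{strich}, we obtain
\[
\mom{\,\norm{\wt u}_{X_n}}_m\le Cn^{-\kappa_1}\quad(n\ge T),\qquad
\mom{\,\norm{\wt u}_{L^{r_0}([0,T]\times\R^d)}}_m\le C_T' .
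\]
The constant $C$ depends on neither $T$ nor $\Lambda$, and $C_T'$ does not depend on $\Lambda$. If $\vartheta<\infty$, then $\wt u$ reaches one of the thresholds. By Chebyshev's inequality,
\[
\wt\PP(\vartheta<\infty)\le C^m\sum_{n\ge T}n^{-2}+(C_T'/\Lambda)^m\le\tfrac12,
\]
once we choose first $T$ and then $\Lambda$ large.

On $\{\vartheta=\infty\}$ we have $u(t)-U(t,n)u(n)=\sum_{j\ge n}z_j(t)$ for $t\ge n\ge T$. By \eqref{zj} and $\kappa p>1$, the series $\sum_j\sup_t\norm{z_j(t)}_2$ converges almost surely. Thus the event $\Sigma$ defined by \eqref{cauchy} has $\wt\PP(\Sigma)\ge\frac12$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{lower}
\PP(\Sigma)\ge\frac1{4H}.
\end{equation}

\emph{The zero-one law.} Let $n$ be an integer and let $\mathcal E\in\cF_n$ have positive probability. Under $\PP(\,\cdot\,|\mathcal E)$, the process $u(n+\cdot)$ solves \eqref{NLS} with the shifted noise, and its mass is at most $M$. The event $\Sigma$ is unchanged by the shift. So \eqref{lower} gives $\PP(\Sigma|\cF_n)\ge1/(4H)$ almost surely, for every $n$. By L\'evy's zero-one law these conditional probabilities converge to $\mathbf 1_\Sigma$. Hence $\PP(\Sigma)=1$.

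Finally, apply Lemma \ref{lem:profile} conditionally on $\cF_n$. Almost surely, each of the waves $U(t,n)u(n)$ has the limiting profile in \eqref{profile}. By \eqref{cauchy}, so does $u$.\qed

\subsection{Proof of Theorem \ref{thm:main}(ii)}\label{sec:no}
We adapt the argument of Strauss and Barab \cite{St,Ba}. Let $\gamma=\frac{3d}4(p-1)\le1$ and $I_T=\int_1^Tt^{-\gamma}\di t$, so that $I_T\to\infty$. Fix an integer $n$ and $\eta>0$, and put
\[
v(t)=U(t,n)u(n),\qquad\mathcal E_n=\Big\{\sup_{t\ge n}\norm{u(t)-v(t)}_2\le\eta\Big\}.
\]
Below, $c$ and $C$ are positive, deterministic, and independent of $n$ and $\eta$.

The noise cancels in It\^o's formula for $\ip{v,u}$, leaving $\di\ip{v,u}=-\im\mu\ip{v,N(u)}\di t$. Thus
\begin{equation}\label{bounded}
\Big|\int_n^T\Re\ip{v,N(u)}\,\di t\Big|\le2\norm{u_0}_2^2/|\mu| .
\end{equation}
Considering separately $|u-v|\le|v|/2$ and $|u-v|>|v|/2$, we have the pointwise bound $\Re(\bar vN(u))\ge c|v|^{p+1}-C|v||u-v|^p$. With $r=2/(2-p)$, H\"older's inequality gives on $\mathcal E_n$
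\begin{equation}\label{barab}
\Re\ip{v,N(u)}\ge c\norm v_{p+1}^{p+1}-C\eta^p\norm v_r .
\end{equation}
By Lemma \ref{lem:profile}, the mass of $v(t)$ in the ball $|x|\le t^{3/2}$ converges almost surely to a positive constant. H\"older's inequality on this ball gives $\norm{v(t)}_{p+1}^{p+1}\ge ct^{-\gamma}$ for all large $t$. From \eqref{bounded} and \eqref{barab} we conclude that
\[
\liminf_{T\to\infty}\frac1{I_T}\int_n^T\norm{v(t)}_r\,\di t\ge c\eta^{-p}\qquad\text{almost surely on }\mathcal E_n .
\]

On the other hand, $\frac{3d}2(\frac12-\frac1r)=\gamma$, and the pair $(3/\gamma,r)$ is admissible. Apply Theorem \ref{thm:linear} conditionally on $\cF_n$. Its first term is integrable in time by the Strichartz estimate, so $\E\int_n^T\norm{v(t)}_r\di t\le C(1+I_T)$. Fatou's lemma now gives $\PP(\mathcal E_n)\le C\eta^p$. If $u$ scatters, then $\mathcal E_n$ occurs for all large $n$. The probability of scattering is therefore at most $C\eta^p$, and $\eta$ is arbitrary.\qed

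\begin{thebibliography}{99}

\bibitem{BN} G. Bal and A. Nair, \emph{Complex Gaussianity of long-distance random wave processes}, arXiv preprint (2024).

\bibitem{Ba} J. E. Barab, \emph{Nonexistence of asymptotically free solutions for a nonlinear Schr\"odinger equation}, J. Math. Phys. \textbf{25} (1984).

\bibitem{BKKS} F. G. Bass, Yu. S. Kivshar, V. V. Konotop and Yu. A. Sinitsyn, \emph{Dynamics of solitons under random perturbations}, Phys. Rep. \textbf{157} (1988).

\bibitem{dBD} A. de Bouard and A. Debussche, \emph{A stochastic nonlinear Schr\"odinger equation with multiplicative noise}, Comm. Math. Phys. \textbf{205} (1999).

\bibitem{BM} Z. Brze\'zniak and A. Millet, \emph{On the stochastic Strichartz estimates and the stochastic nonlinear Schr\"odinger equation on a compact Riemannian manifold}, Potential Anal. \textbf{41} (2014).

\bibitem{DP} D. A. Dawson and G. C. Papanicolaou, \emph{A random wave process}, Appl. Math. Optim. \textbf{12} (1984).

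\bibitem{FX} C. Fan and W. Xu, \emph{Decay of the stochastic linear Schr\"odinger equation in $d\ge3$ with small multiplicative noise}, Stoch. Partial Differ. Equ. Anal. Comput. \textbf{9} (2021).

\bibitem{FXZ} C. Fan, W. Xu and Z. Zhao, \emph{Long time behavior of stochastic NLS with a small multiplicative noise}, Comm. Math. Phys. \textbf{404} (2023).

\bibitem{Fa} A. C. Fannjiang, \emph{Nonlinear Schr\"odinger equation with a white-noise potential: phase-space approach to spread and singularity}, Physica D \textbf{212} (2005).

\bibitem{FLM} W. Fischer, H. Leschke and P. M\"uller, \emph{On the averaged quantum dynamics by white-noise Hamiltonians with and without dissipation}, Ann. Physik \textbf{7} (1998).

\bibitem{GS} J. Garnier and K. S{\o}lna, \emph{Fourth-moment analysis for wave propagation in the white-noise paraxial regime}, Arch. Ration. Mech. Anal. \textbf{220} (2016).

\bibitem{GMR} N. Glatt-Holtz, J. C. Mattingly and G. Richards, \emph{On unique ergodicity in nonlinear stochastic partial differential equations}, J. Stat. Phys. \textbf{166} (2017).

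\bibitem{HKS} E. Hamza, Y. Kang and J. Schenker, \emph{Diffusive propagation of wave packets in a fluctuating periodic potential}, Lett. Math. Phys. \textbf{95} (2011).

\bibitem{HRZ} S. Herr, M. R\"ockner and D. Zhang, \emph{Scattering for stochastic nonlinear Schr\"odinger equations}, Comm. Math. Phys. \textbf{368} (2019).

\bibitem{HKOS} P. D. Hislop, K. Kirkpatrick, S. Olla and J. Schenker, \emph{Transport of a quantum particle in a time-dependent white-noise potential}, J. Math. Phys. \textbf{60} (2019); arXiv:1807.08317.

\bibitem{Ho} F. Hornung, \emph{The nonlinear stochastic Schr\"odinger equation via stochastic Strichartz estimates}, J. Evol. Equ. \textbf{18} (2018).

\bibitem{JK} A. M. Jayannavar and N. Kumar, \emph{Nondiffusive quantum transport in a dynamically disordered medium}, Phys. Rev. Lett. \textbf{48} (1982).

\bibitem{KS} Y. Kang and J. Schenker, \emph{Diffusion of wave packets in a Markov random potential}, J. Stat. Phys. \textbf{134} (2009).

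\bibitem{PRS} G. Papanicolaou, L. Ryzhik and K. S{\o}lna, \emph{Self-averaging from lateral diversity in the It\^o--Schr\"odinger equation}, Multiscale Model. Simul. \textbf{6} (2007).

\bibitem{Pi} C.-A. Pillet, \emph{Some results on the quantum dynamics of a particle in a Markovian potential}, Comm. Math. Phys. \textbf{102} (1985).

\bibitem{St} W. A. Strauss, \emph{Nonlinear scattering theory}, in Scattering Theory in Mathematical Physics, Reidel, 1974.

\bibitem{Tao} T. Tao, \emph{A sharp bilinear restriction estimate for paraboloids}, Geom. Funct. Anal. \textbf{13} (2003).

\end{thebibliography}
\end{document}
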